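# Homomorphism Indistinguishability Is Undecidable over Minor-Free Classes of Unbounded Tree-Width

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two graphs are homomorphism indistinguishable over a class $\mathcal F$ if every member of $\mathcal F$ has equally many homomorphisms to both. Seppelt proved a counterpart of Courcelle's theorem for this relation: it can be tested in randomised polynomial time whenever $\mathcal F$ is $\mathrm{CMSO}_2$-definable and has bounded tree-width. He conjectured that it is undecidable for every proper minor-closed class of unbounded tree-width.

We prove this conjecture without any closure assumption. The relation is undecidable over *every* class that excludes some minor and has unbounded tree-width. Our use of labels to avoid closure assumptions draws on the method of Ganian et al. for $\mathrm{MSO}_1$ lower bounds, in which vertex labels make a graph of large tree-width simulate an arbitrary graph.

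The proof also confirms a conjecture of Roberson: homomorphism counts from a class that excludes a minor do not determine graphs up to isomorphism.

## 1 Introduction

Lovász [9] proved that graphs $G$ and $H$ are isomorphic exactly when $\hom(F,G)=\hom(F,H)$ for all graphs $F$. If these equalities hold for all $F$ in a class $\mathcal F$, then $G$ and $H$ are *homomorphism indistinguishable over $\mathcal F$*. We write $\mathrm{HomInd}(\mathcal F)$ for the problem of deciding this, given $G$ and $H$.

Several well-studied relaxations of isomorphism have this form. The graphs of tree-width at most $k$ give $k$-dimensional Weisfeiler–Leman equivalence [6], and the planar graphs give quantum isomorphism [11]. The first relation is decidable in polynomial time and the second is undecidable. This suggests that tree-width marks the border here, much as it does for monadic second-order model-checking.

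### 1.1 Related prior work

On the algorithmic side there is a general meta-theorem.

**Theorem 1.1** (Seppelt [16]). *If $\mathcal F$ has bounded tree-width and is definable in counting monadic second-order logic $\mathrm{CMSO}_2$, then $\mathrm{HomInd}(\mathcal F)$ is in $\mathrm{coRP}$.*

Decidability has since been extended to $\mathrm{CMSO}_1$-definable classes of bounded clique-width [3]. On the other side, the planar case rests on quantum groups and on Slofstra's embedding theorem for solution groups.

**Theorem 1.2** (Mančinska and Roberson [11], using [1, 17]). *Homomorphism indistinguishability over planar graphs is undecidable.*

**Conjecture 1.3** (Seppelt [16]). *$\mathrm{HomInd}(\mathcal F)$ is undecidable for every proper minor-closed class $\mathcal F$ of unbounded tree-width.*

Every such class contains the planar graphs, but undecidability does not pass to larger classes. For example, the 2-degenerate graphs already yield isomorphism [6]. A proof of Conjecture 1.3 must therefore also establish the following.

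**Conjecture 1.4** (Roberson [13]). *For every $t$ there are non-isomorphic graphs that are homomorphism indistinguishable over the $K_t$-minor-free graphs.*

The closest result known to us is due to Neuen and Seppelt [12]. They proved the corresponding statement for vortex-free classes, including classes of bounded genus, and showed that it fails for excluded topological minors.

For model-checking, lower bounds that hold on whole families of classes of large tree-width were obtained by Kreutzer and Tazari [8]. Ganian, Hliněný, Langer, Obdržálek, Rossmanith and Sikdar [7] observed that the witnessing structure need not be constructed. They receive a system of crossing paths as advice, and use vertex labels to make it represent an arbitrary graph.

### 1.2 New contribution

**Theorem 1.5** (see Theorem 4.1). *Let $\mathcal F$ be any class of graphs such that*

a) *some graph is a minor of no member of $\mathcal F$, and*

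b) *the tree-width of $\mathcal F$ is unbounded.*

*Then $\mathrm{HomInd}(\mathcal F)$ is undecidable, and in fact $\Pi^0_1$-hard.*

We use a clique $K_N$ that depends only on the excluded minor. Its edges are represented by crossing paths, which vertex labels select inside any graph of large tree-width. This selection by labels draws on [7]. The argument differs from [7] in three ways.

(I) The labels are linear equations, and a labelling is part of a homomorphism into a target graph. A homomorphism count sums over all labellings, so we never have to find a witness in $\mathcal F$ or a labelling of it. No closure, density or effectiveness assumption is needed.

(II) Our labels can keep two crossing paths apart only if a given word is trivial in a fixed group. This is the source of undecidability.

(III) The labelling is not under our control. We must show that, for a non-trivial word, *no* labelling of *any* $K_t$-minor-free graph simulates $K_N$. This is the main work, and it includes the treatment of vortices.

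**Theorem 1.6** (see Theorem 5.1 and Corollary 6.1). *Conjectures 1.3 and 1.4 hold.*

**Paper organization.** Section 2 collects the results we quote. Section 3 contains the construction and its analysis, and Section 4 derives the main theorem. Section 5 treats Roberson's conjecture, Section 6 treats minor-closed and definable classes, and Section 7 concludes.

## 2 Preliminaries

### 2.1 Graphs and cuts

Graphs are finite and simple, while multigraphs may have loops and parallel edges. An edge has two *legs*, one at each end. We identify sets with vectors over $\mathbb F_2$.

The *cut* $\delta(U)$ is the set of edges with exactly one end in $U$. The map $\delta$ is linear, and we write $\delta(v)$ for $\delta(\{v\})$. A vertex set $Z$ *covers* a set of edges if each of these edges has an end in $Z$.

**Observation 2.1.** *Let $X$ be $k$-connected and $|Z|<k$. If $Z$ covers $\delta(U)$, then exactly one of $U$ and $V(X)\setminus U$ is contained in $Z$. Every non-empty cut of $X$ has at least $k$ edges.*

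We use three standard facts [4].

- $K_t$-minor-free graphs are $2^t$-colourable.
- A graph drawn in a surface of Euler genus $\gamma$ has a vertex of degree at most $6+2\gamma$.
- For all $k$ and $g$ there is a bipartite $k$-connected graph of girth at least $g$. This combines Erdős's graphs of large girth and average degree with Mader's theorem on highly connected subgraphs.

### 2.2 Excluded minors

Surfaces are closed and connected. Drawings have no crossings unless stated otherwise, and their faces need not be discs.

**Theorem 2.2** (Robertson and Seymour [14]). *Every planar graph is a minor of all graphs of sufficiently large tree-width.*

We use the structure theorem of [15] in the refined form of [5, Theorem 4].

**Theorem 2.3.** *For every $t$ there is $\alpha\ge1$ such that every $K_t$-minor-free graph $F$ has a tree-decomposition of adhesion at most $\alpha$ in which every bag $B$ has the following structure. There is a set $A\subseteq B$ with $|A|\le\alpha$ such that $F[B]-A$ is an edge-disjoint union $F_0\cup F_1\cup\dots\cup F_p$, where $p\le\alpha$, and:*

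i) *$F_0$ is drawn in a surface of Euler genus at most $\alpha$.*

ii) *The* vortices *$F_1,\dots,F_p$ are vertex-disjoint. For each $F_i$ there is a closed disc that meets the drawing exactly in the vertices of $F_0\cap F_i$, which lie on its boundary. If these are $w_1,\dots,w_m$ in cyclic order, then $F_i$ has a path-decomposition $(Y_1,\dots,Y_m)$ with $w_j\in Y_j$ and $|Y_j|\le\alpha$.*

iii) *For each bag $B'$ adjacent to $B$, the set $S=(B\cap B')\setminus A$ is contained in a part $Y_j$ of a vortex, or consists of at most three vertices of $F_0$. In the second case some closed disc meets the drawing exactly in $S$, which lies on its boundary.*

*The discs of the vortices and of the distinct sets $S$ have pairwise disjoint interiors.*

In [5], the sets of the second kind appear as vertices, edges and facial triangles of the drawn part of the torso. This supplies the discs in (iii).

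### 2.3 Groups

Fix a finitely presented group $\Gamma$ whose word problem is $\Sigma^0_1$-complete (Novikov–Boone; see [10]). We need van Kampen's lemma [10] in its dual form. A *disc drawing* is a multigraph drawn in a disc, some of whose edges may end on the boundary.

**Lemma 2.4.**

i) *Label the edges of a disc drawing by group elements of order at most two. If the cyclic product around each interior vertex is $1$, then so is the product along the boundary.*

ii) *Consider a presentation whose relators are positive words and include the square of each generator. Every positive word that represents $1$ can be read along the boundary of a disc drawing, labelled by generators, in which a relator is read around each interior vertex.*

## 3 Key Technical Concepts

**Proof outline.** We start from the inconsistent parity system on $K_N$. For every pair of disjoint edges we add a gadget that depends on a word $w$. If $w=1$ in $\Gamma$, the gadgets allow edges to cross, so a planar labelled graph exhibits the inconsistency.

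Suppose that $w\ne1$ and that a $K_t$-minor-free graph exhibits the inconsistency. We move its certificate onto a surface (Lemma 3.7) and remove the gadgets (Lemma 3.8). We then obtain a contradiction from Euler's formula (Lemma 3.9), in the manner of small cancellation theory.

### 3.1 A conditional crossing gadget

Let $P$ be a finite set of non-zero vectors over $\mathbb F_2$, called *points*. A *line* is a set of three points with sum zero. Let $\Lambda$ be the group with generators $\hat p$ for $p\in P$, and with relators $\hat p^2$ and $\hat p\hat q\hat r$ for every line $\{p,q,r\}$ in every order. Put $\hat0=1$. Then $p\mapsto\hat p$ is a homomorphism on the span of any line.

The group $\Lambda$ is a solution group in the sense of [17]. We need a version of Slofstra's undecidability result in which *all* zero-sum triples are relators, so we give a direct proof.

**Lemma 3.1.** *From a word $w$ over the generators of $\Gamma$ one can compute a space $W$, a point set $P\subseteq W$, and two distinct* terminals *$e,f\in P$ with $e+f\notin P$, such that:*

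a) *if $w=1$ in $\Gamma$, then $(\hat e\hat f)^2=1$ in $\Lambda$;*

b) *otherwise $\hat e\hat f$ has infinite order, so that $\langle\hat e,\hat f\rangle$ is the free product $\mathbb Z_2*\mathbb Z_2$.*

*Proof.* Add to $\Gamma$ generators $g_1,g_2$ and the relation $g_1=wg_2w^{-1}g_2^{-1}$. This presents $\Gamma*\mathbb Z$, with generators $g_1,\dots,g_m$, say. The element $g_1$ is trivial if $w=1$ and has infinite order otherwise.

Let $S=\{s_1,\dots,s_{2m}\}$. In each relator replace $g_i$ by $s_{2i-1}s_{2i}$ and $g_i^{-1}$ by $s_{2i}s_{2i-1}$, and append $s_1^4$. Call the resulting set of words $R$, and let
$$\Gamma_w=\langle S\mid s^2\ (s\in S),\ R\rangle.$$
If $w=1$, then $s_1s_2=1$ in $\Gamma_w$. If $w\neq1$, then $s_1s_2$ has infinite order. To see this, amalgamate $\Gamma*\mathbb Z$ successively with a dihedral group along each $\langle g_i\rangle$. In the resulting overgroup each $g_i$ is a product of two involutions, so $\Gamma_w$ maps to it with $s_1s_2\mapsto g_1$.

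*The points.* For each $r=r_1\cdots r_\ell\in R$ take new symbols $a_r$ and $y_{r,1},\dots,y_{r,\ell}$. Let $Y$ be the set of all $y$-symbols. Let $W$ be the space with basis $S\cup Y\cup\{a_r:r\in R\}$, factored by the vectors $\sum_i(r_i+y_{r,i})$ for $r\in R$. The points are
$$s,\quad y,\quad s+y\quad(s\in S,\ y\in Y),\qquad a_{r,i}=a_r+\sum_{j\le i}(r_j+y_{r,j})\quad(i\in\mathbb Z_\ell).$$
The terminals are $e=s_1$ and $f=s_2$.

We claim that these vectors are distinct and non-zero, and that the only lines are
$$\{s,\ y,\ s+y\}\qquad\text{and}\qquad\{a_{r,i-1},\ a_{r,i},\ r_i+y_{r,i}\}.$$
Every non-empty sum of the factored vectors contains at least four $y$-symbols. So a sum of at most three points of the first three kinds vanishes only if it vanishes formally. A bipartite graph has no triangles, so this leaves only the lines of the first type.

A vanishing sum of at most three listed vectors that involves an $a$-point involves exactly two, say $a_{r,i}$ and $a_{r,j}$ with $i\ne j$. In every representative of $a_{r,i}+a_{r,j}$, the indices $l$ for which $y_{r,l}$ occurs form one of the two cyclic intervals between $i$ and $j$. This sum is therefore non-zero, and it is a point only if $i$ and $j$ are consecutive. The claim follows, and it implies $e+f\notin P$.

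*Proof of (a).* In $\Lambda$ every $\hat s$ commutes with every $\hat y$. For $r\in R$,
$$(\hat r_1\cdots\hat r_\ell)(\hat y_{r,1}\cdots\hat y_{r,\ell})=\prod_i\hat r_i\hat y_{r,i}=\prod_i\hat a_{r,i-1}\hat a_{r,i}=1 .$$
Hence $\hat r_1\cdots\hat r_\ell$ is central in $\Lambda_S=\langle\hat s:s\in S\rangle$. So $\Lambda_S$ modulo its centre is a quotient of $\Gamma_w$. If $w=1$, then $\hat e\hat f$ is central in $\Lambda_S$. In particular it commutes with $\hat e$, which gives $(\hat e\hat f)^2=1$.

*Proof of (b).* Let $\tau$ exchange the two factors in $(\Gamma_w\times\Gamma_w)\rtimes\langle\tau\rangle$. For $r\in R$ put $h_i=r_1\cdots r_i\in\Gamma_w$, so that $h_0=h_\ell=1$. Define
$$\rho(s)=(s,1),\qquad\rho(y_{r,i})=(1,\,h_{i-1}r_ih_{i-1}^{-1}),\qquad\rho(s+y)=\rho(s)\rho(y),\qquad\rho(a_{r,i})=(h_i^{-1},h_i)\tau .$$
All these elements square to $1$, and
$$\rho(a_{r,i-1})\rho(a_{r,i})=(h_{i-1}^{-1}h_i,\ h_{i-1}h_i^{-1})=\rho(r_i+y_{r,i}).$$
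Three elements of order at most two with product $1$ commute. So $\rho$ defines a homomorphism on $\Lambda$. It sends $\hat e\hat f$ to $(s_1s_2,1)$, which has infinite order. ∎

### 3.2 Labelled graphs and pictures

Fix $w$ and integers $N\ge2$ and $\chi\ge2$. Choose a complement $I$ of the span of $e,f$ in $W$. For every pair of disjoint edges of $K_N$, take a copy of the gadget and identify its terminals with these two edges. All copies lie in the space
$$\mathcal V=\mathbb F_2^{E(K_N)}\oplus\bigoplus_{\{e,f\}}I_{ef}.$$
Let $\pi$ be the projection onto the first summand. Points other than terminals are called *inner*. Since $e+f\notin P$, an inner point has a non-zero component in its own $I_{ef}$.

Take a variable $\xi_p$ for each edge $p$ of $K_N$ and each inner point $p$. Fix a vertex $v_0$. For $b\in\mathbb F_2$ consider the *vertex equations* and *line equations*
$$\sum_{p\in\delta(v)}\xi_p=b\cdot[v=v_0]\quad(v\in V(K_N)),\qquad\xi_p+\xi_q+\xi_r=0\quad(\{p,q,r\}\text{ a line in a copy}).$$

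The graph $G_b$ has a vertex $(c,\beta,i)$ for each equation $c$, each solution $\beta$ of $c$ on the variables of $c$, and each $i\in\{1,\dots,\chi\}$. Vertices $(c,\beta,i)$ and $(c',\beta',i')$ are adjacent if $i\ne i'$ and $\beta,\beta'$ agree on their common variables. This is a variant of the constructions in [1, 2], and the next lemma is the counting argument of [13].

A *labelling* $\varphi$ of a graph $F$ assigns an equation to each vertex. A *$b$-solution* of $\varphi$ chooses a solution of $\varphi(x)$ for each vertex $x$, so that adjacent vertices agree on common variables. We call $\varphi$ *contradictory* if it has no $1$-solution.

**Lemma 3.2.** *A $\chi$-colourable graph $F$ satisfies $\hom(F,G_0)\ne\hom(F,G_1)$ if and only if it has a contradictory labelling.*

*Proof.* Let $n_b(\varphi)$ count the $b$-solutions. Then $\hom(F,G_b)=\hom(F,K_\chi)\sum_\varphi n_b(\varphi)$. The $0$-solutions form a vector space, and the $1$-solutions form a coset of it or the empty set. So $n_1(\varphi)\le n_0(\varphi)$, with strict inequality exactly when $\varphi$ is contradictory. ∎

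**Lemma 3.3.**

a) *If a minor of $F$ has a contradictory labelling, then so does $F$.*

b) *If $w=1$, then some planar graph has a contradictory labelling.*

*Proof.* (a) Give each branch set the label of the vertex it represents, and label the remaining vertices arbitrarily. A $1$-solution would be constant on branch sets, and would induce a $1$-solution on the minor.

(b) Draw $K_N$ in the plane with straight edges in general position. Only disjoint edges cross. Replace each crossing of edges $e,f$ by a disc drawing for $\hat e\hat f\hat e\hat f$ in their copy of the gadget. Such a drawing exists by Lemmas 3.1(a) and 2.4(ii). Suppress the vertices that correspond to relators $\hat p^2$, and discard closed curves.

Each remaining vertex corresponds to a vertex equation or a line equation, and has exactly one leg for each variable of that equation. In particular there are no loops. Label each vertex by its equation. In a $1$-solution both ends of an edge give its variable the same value. Each vertex equation is used once, so adding all the equations gives $0=1$. Merging parallel edges does not change the solutions. ∎

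To analyse contradictory labellings, we pass to their dual certificates. For a complete subgraph $K$ of $K_N$, let $\mathcal V_K$ be the summand of $\mathcal V$ that belongs to the edges of $K$ and to pairs of these edges. Cuts are now taken in $K$.

**Definition 3.4.** A *picture over $K$* is a multigraph with a *value* $z(a)\in\mathcal V_K$ on each edge $a$ and a set $U_x\subseteq V(K)$ at each vertex $x$. The values on the legs at $x$ must sum to $\delta(U_x)$. Each vertex $x$ is of one of two kinds.

- A *branch vertex* has a *colour* $v\in V(K)$. All values at $x$ are subsets of $\delta(v)$, and $U_x\subseteq\{v\}$. We put $Z_x=\{v\}$.
- At a *line vertex*, all values lie in the span of one line of the copy for some pair $\{e,f\}$, and $U_x=\emptyset$. We let $Z_x$ consist of the four ends of $e$ and $f$.

Every vertex $x$ satisfies
$$U_x\subseteq Z_x,\qquad Z_x\text{ covers }\pi z(a)\text{ for all legs }a\text{ at }x,\qquad\sum_{a\text{ at }x}\pi z(a)=\delta(U_x).\tag{1}$$
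For a vertex set $S$ put $U(S)=\sum_{x\in S}U_x$ and $Z(S)=\bigcup_{x\in S}Z_x$. Summing (1) over $S$ gives
$$\delta(U(S))=\sum_{a\text{ leaving }S}\pi z(a).\tag{2}$$
Hence the sum of all the sets $U_x$ is $\emptyset$ or $V(K)$. In the second case the picture is *odd*.

To *restrict* a picture to a complete subgraph $K'$, project all values to $\mathcal V_{K'}$ and intersect each $U_x$ with $V(K')$. A line vertex whose copy does not survive has only the values $0$ and at most one terminal left, so it becomes a branch vertex. Restriction preserves oddness, and (1) still holds with $Z_x\cap V(K')$.

**Lemma 3.5.** *A graph with a contradictory labelling carries an odd picture over $K_N$.*

*Proof.* The $1$-solutions are defined by a linear system. It consists of one equation per vertex, and one equality per edge and common variable. Some subset of these constraints sums to $0=1$.

Let $z(a)$ be the sum of the vectors $p$ for which the equality for $\xi_p$ on $a$ is selected. Put $U_x=\{v\}$ if $x$ is labelled by the vertex equation of $v$ and this constraint is selected. Otherwise put $U_x=\emptyset$.

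All unknowns at $x$ cancel, and a line sums to zero in $\mathcal V$. So the values at $x$ sum to $\delta(U_x)$. The right-hand sides sum to $1$, so $v_0\in\sum_xU_x$. ∎

### 3.3 Moving a picture onto a surface

Fix $t$, take $\alpha$ from Theorem 2.3, and put $D=4\alpha$ and $\kappa=2\alpha+1$.

A *diagram over $K$* is a multigraph drawn in a surface of Euler genus $\gamma$, with values $z(a)\in\mathcal V_K$ and sets $U_x\subseteq V(K)$. It has three kinds of vertices.

- *Branch vertices* are as before.
- At a *gadget vertex*, all values are zero or points of one copy, and they sum to zero. Their images in $\Lambda$ have product $1$ in cyclic order. Every leg with an inner value belongs to a loop. The sets $U_x=\emptyset$ and $Z_x$ are as for line vertices.
- A *wild vertex* is only required to satisfy (1) for some set $Z_x$ with $|Z_x|\le D$.

In addition, $p\ge1$ wild vertices are designated as *centres*, where $\gamma+p\le\kappa$. Every wild vertex must be joined to a centre by a path of length at most two that consists of wild vertices. Equation (2), oddness and restriction apply to diagrams as they do to pictures.

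The next lemma is the reason why all zero-sum triples were made into lines.

**Lemma 3.6.** *Let $|V(K)|\ge20$. Suppose that each of $a_1,a_2,a_3\in\mathcal V_K$ is a point or a subset of some $\delta(v)$, and that $a_1+a_2+a_3=\delta(U)$ with $|U|\le12$. Then there is a disc drawing with boundary legs $a_1,a_2,a_3$ whose interior vertices are branch and line vertices with $\sum_xU_x=U$.*

*Proof.* The components in the spaces $I_{ef}$ must cancel. So none, two or all three of the $a_i$ are inner points, and these belong to one copy, say the copy for $\{e,f\}$.

If all three are inner, then $\delta(U)\subseteq\{e,f\}$. By Observation 2.1, $U=\emptyset$, and a single line vertex suffices.

Suppose that $a_1,a_2$ are inner and $a_3\subseteq\delta(v)$. Then $a'=a_1+a_2\subseteq\{e,f\}$, so the cut of $U\setminus\{v\}$ in $K-v$ has at most two edges. Hence $U\subseteq\{v\}$ and $a'=a_3+\delta(U)\subseteq\delta(v)$. Since $e$ and $f$ are disjoint, $a'$ is $0$, $e$ or $f$. Use a line vertex with legs $a_1,a_2,a'$, joined to a branch vertex with legs $a',a_3$ and set $U$.

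Finally, suppose that $a_i\subseteq\delta(v_i)$ for all $i$. Then $U\subseteq\{v_1,v_2,v_3\}$ by Observation 2.1. For each distinct $v$ among the $v_i$, create a branch vertex with set $U\cap\{v\}$ that receives the legs $a_i$ with $v_i=v$. Let $b_v\subseteq\delta(v)$ be the sum of these legs and $\delta(U\cap\{v\})$. The $b_v$ sum to zero. So every edge in $b_v$ has the form $vv'$ and also lies in $b_{v'}$. For each such edge, join the two branch vertices by an edge of value $vv'$. This adds at most a triangle. ∎

**Lemma 3.7.** *Let $N\ge4\alpha+20$. If a $K_t$-minor-free graph $F$ carries an odd picture over $K_N$, then there is an odd diagram of Euler genus at most $\alpha$ over some $K$ with $|V(K)|\ge N-4\alpha$.*

*Proof.* Take the tree-decomposition from Theorem 2.3.

*Choosing a bag.* An edge of the tree with adhesion set $S$ splits $V(F)\setminus S$ into sets $S_1$ and $S_2$. By (1) and (2), $Z(S)$ covers $\delta(U(S_i))$. Moreover $U(S_1)+U(S_2)+U(S)=V(K_N)$ and $U(S)\subseteq Z(S)$. By Observation 2.1, exactly one $U(S_i)$ is contained in $Z(S)$. Orient the tree edge away from that side.

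Let $B$ be a sink of this orientation. For each adjacent bag $B'$, let the *piece* $Q$ consist of the vertices outside $B$ in the branch through $B'$. Then $U(Q)\subseteq Z(B\cap B')$.

*Apices.* Restrict the picture to $K=K_N-Z(A)$, and keep the sets $Z_x\cap V(K)$ as covers. All edges at $A$ now have value zero, and $U_x=\emptyset$ for $x\in A$. Delete $A$.

For each set $S$ of the form $(B\cap B')\setminus A$, merge all the corresponding pieces into one vertex $q_S$, adding their sets $U_x$. Delete loops at $q_S$, and merge parallel edges by adding their values. The neighbours of $q_S$ remain branch or line vertices. The values at $q_S$ sum to $\delta(U_{q_S})$, and $U_{q_S}\subseteq Z(S)$.

If $S=\emptyset$, discard $q_S$. If $S$ has a disc as in Theorem 2.3(iii), replace $q_S$ by the drawing from Lemma 3.6 in that disc. Otherwise $S\subseteq Y_j$ for some part $Y_j$ of a vortex. In that case add $q_S$ and its edges to that vortex, and give $q_S$ the *home* $j$.

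*Vortices.* Consider a vortex with parts $Y_1,\dots,Y_m$. Give $w_j$ the home $j$. Give every other original vertex of the vortex a home $j$ such that it lies in $Y_j$. In the disc of the vortex, draw a path $q_1\cdots q_m$, the edges $q_jw_j$, and a centre adjacent to all $q_j$. Initially all the new values are zero, and the centre has the empty set.

Represent $w_j$ by itself, and every other vertex with home $j$ by $q_j$. For each edge $xy$ of the vortex, add $z(xy)$ to all edges of the path between the representatives of $x$ and $y$ that avoids the centre. Let $U_{q_j}$ be the sum of the sets of the vertices represented by $q_j$. Now delete the old vortex, except for the vertices $w_j$.

The value on $q_jw_j$ is the sum of the values of the old vortex edges at $w_j$. So $w_j$ remains a branch or line vertex. An edge routed through $q_jq_{j+1}$ has an end in $Y_j\cap Y_{j+1}$, because the parts containing any one vertex form an interval. Hence $q_j$ satisfies (1) with the set $Z(Y_j)$, which has size at most $D$. Declare the vertices $q_j$ and the centre wild. If there is no vortex, add an isolated centre.

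*Inner edges.* At a line vertex, the product of the images of the values in $\Lambda$ is $1$ in any order. Repeatedly contract non-loop edges that have an inner value and no wild end. Both ends of such an edge belong to the same copy. Contraction preserves the zero sum and the trivial cyclic product.

Finally, declare wild every resulting vertex that has an edge with an inner value to some $q_j$. Such a vertex is at distance two from a centre. All other non-wild vertices are now branch or gadget vertices. No step has changed $\sum_xU_x$, so the diagram is odd. ∎

### 3.4 Removing the gadgets

**Lemma 3.8.** *Let $w\ne1$ and $n\ge6$. Suppose there is an odd diagram of Euler genus $\gamma$ over some $K$ with $|V(K)|\ge n+4\gamma$. Then there is such a diagram, possibly with different $K$ and $\gamma$, that has no gadget vertices.*

*Proof.* An *inner loop* is a loop with an inner value at a gadget vertex. Among all diagrams as in the statement, minimise first $\gamma$ and then the total number of gadget vertices and inner loops. Suppose that a gadget vertex exists.

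*Every gadget vertex has an inner loop.* Suppose that $x$ has none, and delete the edges of value zero at $x$. The cyclic word at $x$ is then a trivial word in $\langle\hat e,\hat f\rangle=\mathbb Z_2*\mathbb Z_2$. If it is non-empty, it has two equal consecutive letters. Move these two legs to a new branch vertex with empty set, and repeat. Eventually $x$ is isolated and can be deleted, contrary to minimality.

*Every inner loop separates the surface.* Let $c$ be a non-separating inner loop at $x$. Restrict to $K-Z_x$, which loses four vertices of $K$. All edges at $x$ now have value zero, so we may delete $x$ and these edges. The curve $c$ is then disjoint from the drawing. Cutting along it and capping with discs lowers $\gamma$, contrary to minimality.

*Every inner loop bounds a disc without wild vertices.* Let $S_1$ and $S_2$ be the vertex sets on the two sides of an inner loop $c$ at $x$, where $x$ belongs to the copy for $\{e,f\}$. By (2), $\delta(U(S_i))\subseteq\{e,f\}$, so this cut is empty. We may therefore assume that $U(S_1)=V(K)$ and $U(S_2)=\emptyset$. Call the second side *even*.

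Suppose that the even side is not a disc, or that it contains a centre. Replace it, with everything drawn in it, by an empty disc. Declare $x$ wild and make it a centre. The remaining projected values at $x$ sum to zero, so (1) holds. Paths of wild vertices did not use $x$, so every remaining wild vertex still has its path to a centre. Neither $\gamma$ nor $\gamma+p$ has increased, and the diagram is still odd. It has fewer gadget vertices, a contradiction. So the even side is a disc without centres, and hence without wild vertices.

*An innermost loop.* Choose an inner loop $c$, at $x$ say, whose even side $\Delta$ is minimal under inclusion. Another inner loop drawn in $\Delta\cup\{x\}$ would bound a smaller disc inside $\Delta$. That disc would be its even side, because the other side contains a centre. So there is no such loop. Hence all vertices in $\Delta$ are branch vertices, and the legs of $x$ that enter $\Delta$ have values $0$, $e$ or $f$.

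Choose vertex-disjoint triangles $C_e\ni e$ and $C_f\ni f$ in $K$. Label each edge $a$ in $\Delta$ by
$$\hat e^{\,|z(a)\cap C_e|}\,\hat f^{\,|z(a)\cap C_f|}.$$
At a branch vertex only one of the two factors can be non-trivial, since its colour lies on at most one triangle. A cut meets each triangle in an even number of edges, so the product around the vertex is $1$. By Lemma 2.4(i), the legs of $x$ that enter $\Delta$ spell a trivial word in $\Lambda$. Their values also sum to zero.

We may thus delete $c$ together with everything in $\Delta$, and $x$ remains a gadget vertex. The diagram is still odd and has fewer inner loops. This is the final contradiction. ∎

### 3.5 Diagrams without gadgets

**Lemma 3.9.** *There is $n_0$, depending only on $t$, such that no diagram without gadget vertices over a complete graph on at least $n_0$ vertices is odd.*

*Proof.* Put $d=3D$ and $k=4d+4$. Fix a bipartite $k$-connected graph $X$ of girth at least $2d+2\kappa+8$. Note that $|V(X)|\ge2k$. By Ramsey's theorem, choose $n_0$ so that every colouring of $E(K_{n_0})$ with $2^\kappa$ colours has a monochromatic clique on $|V(X)|$ vertices.

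Suppose that an odd diagram without gadget vertices is drawn in a surface $\Sigma$. Replace each value by its image under $\pi$.

**Step 1: states.** For each centre choose a base point in an incident face, and let $O$ be the set of base points. The space $H_1(\Sigma,O;\mathbb F_2)$ has dimension $\gamma+p-1\le\kappa$. Represent a basis by curves that avoid the vertices and cross the edges transversally.

The *crossing sum* of a curve is the sum of the values of the edges it crosses, with multiplicity. It is a subset of $E(K)$. Colour each edge of $K$ by the set of basis curves whose crossing sums contain it, and place $X$ inside a monochromatic clique. Intersect all values with $E(X)$, and all sets $U_x$ and $Z_x$ with $V(X)$.

From now on cuts are taken in $X$. Property (1) still holds, and $\sum_xU_x=V(X)$. The crossing sum of each basis curve is $\emptyset$ or $E(X)$. Both are cuts, because $X$ is bipartite.

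A *state* is an element of $\mathbb F_2^{E(X)}$ modulo cuts. By (1), the values form a $1$-cycle with coefficients in the space of states. So the crossing sum of a curve, taken modulo cuts, depends only on its class in $H_1(\Sigma,O;\mathbb F_2)$. It therefore vanishes on all closed curves and on all curves with both ends in $O$.

Give each face the state obtained as the crossing sum of any path from $O$ to that face. The states on the two sides of an edge then differ by its value.

Let $\|\sigma\|$ be the least size of a vertex set that covers some representative of $\sigma$. A state $\sigma$, or a face with that state, is *light* if $\|\sigma\|\le d$, and *heavy* otherwise. The states of two faces at a vertex $x$ differ by a vector covered by $Z_x$. Each wild vertex is within two wild steps of a centre, so
$$\text{every face incident with a wild vertex is light.}\tag{3}$$
Delete all edges of value zero, and all branch vertices whose colours lie outside $X$. These vertices are isolated and have empty sets. States remain well defined and (3) persists. The centres play no further role.

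**Step 2: a heavy state has few light neighbours.** We claim that, if $\sigma$ is heavy, then any cycle of $X$ has at most $2d+1$ edges $a$ for which $\sigma+a$ is light.

Let $a\ne a'$ be two such edges. Let $r$ and $r'$ represent $\sigma+a$ and $\sigma+a'$, and let them be covered by sets $Z$ and $Z'$ of size at most $d$. The set $Z'$ does not cover $a'$, since $\sigma$ is heavy.

The vector $r+r'+a+a'$ is a cut. Its trace on the $3$-connected graph $X-(Z\cup Z')$ is contained in $\{a,a'\}$, and is therefore empty. Hence $Z$ covers $a'$. For fixed $a$ and $Z$, this leaves at most $2d$ choices of $a'$ on the cycle.

**Step 3: removing heavy faces.** Call an edge *bichromatic* if it joins branch vertices of different colours $u$ and $v$. Its value is then the edge $uv$ of $X$. Consider all drawings in $\Sigma$ with branch and wild vertices over $X$, non-zero values, $\sum_xU_x=V(X)$, and an assignment of states that satisfies (3). Choose one with the fewest bichromatic edges. We claim that no heavy face is incident with a bichromatic edge.

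Suppose that a heavy face with state $\sigma$ has a bichromatic edge on one of its boundary walks. By (3), this walk contains only branch vertices. Their colours trace a closed walk in $X$, with one step for each bichromatic edge.

Assume that this closed walk backtracks. That is, two cyclically consecutive steps go from $u$ to $v$ and back, along edges $xy$ and $y'x'$, where $y$ and $y'$ have colour $v$. These two edges are distinct. Otherwise the face would lie on both sides of one edge, and $\{uv\}$ would be a cut.

Draw an arc in the face, close to the boundary walk, between the midpoints of the two edges. Cut both edges there and reconnect them along the two sides of the arc. This replaces them by edges $xx'$ and $yy'$ of value $uv$. Give the strip between the new edges the state $\sigma+uv$, which agrees with the states beyond both old edges. All requirements still hold, and there are two fewer bichromatic edges. This contradicts our choice.

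So the closed walk does not backtrack, and it contains all edges of some cycle $C$ of $X$. Across the corresponding bichromatic edges lie faces with the states $\sigma+a$, for $a\in E(C)$. These states differ from each other and from $\sigma$, as $X$ has no cut of size one or two. By Step 2, at least $|E(C)|-2d-1\ge2\kappa+7$ of them are heavy.

Thus the heavy faces incident with bichromatic edges span, in the dual, a simple graph of minimum degree at least $2\kappa+7$. This graph can be drawn in $\Sigma$, which is impossible. The claim follows.

**Step 4: counting.** Let $M$ be a component of the subgraph induced by the branch vertices of one colour $v$. The states of the faces incident with $M$ differ by subsets of $\delta(v)$.

If no edge leaves $M$, then $U(M)\subseteq\{v\}$ has an empty cut. So $U(M)=\emptyset$, and we ignore $M$. If an edge leaves $M$, then it is bichromatic or has a wild end. In either case $M$ is incident with a light face.

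Consequently every face $\phi$ incident with a vertex that is not ignored has a representative $r_\phi$ covered by a set $Z_\phi$ of size at most $d+1$. Fix these choices.

If a cut $c$ is covered by fewer than $k$ vertices, let $S(c)$ be the unique set with $|S(c)|<k$ and $\delta(S(c))=c$. By Observation 2.1, this set exists and is contained in the cover. If $c$ and $c'$ have a common cover of size less than $k$, then $S(c+c')=S(c)+S(c')$.

For an edge $a$ with faces $\phi,\phi'$ on its two sides, the vector $c_a=z(a)+r_\phi+r_{\phi'}$ is a cut. Let $a_1,\dots,a_m$ be the legs at a vertex $x$ in cyclic order, with $a_j$ between the faces $\phi_{j-1}$ and $\phi_j$, where $\phi_m=\phi_0$. The partial sum
$$c_{a_1}+\dots+c_{a_j}=z(a_1)+\dots+z(a_j)+r_{\phi_0}+r_{\phi_j}$$
and the next term $c_{a_{j+1}}$ are both covered by $Z_x\cup Z_{\phi_0}\cup Z_{\phi_j}\cup Z_{\phi_{j+1}}$. This set has at most $D+3(d+1)<k$ elements. By induction on $j$,
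$$\sum_{j=1}^mS(c_{a_j})=S(\delta(U_x))=U_x .$$
Now sum over all vertices that are not ignored. Every edge contributes twice, so $\sum_xU_x=\emptyset$. This contradicts oddness. ∎

## 4 The Main Theorem

**Theorem 4.1.** *For every $t$ there is an algorithm that, given a word $w$ over the generators of $\Gamma$, outputs graphs $G_0,G_1$ with the following properties.*

a) *If $w=1$, then $\hom(F,G_0)\ne\hom(F,G_1)$ for every $K_t$-minor-free graph $F$ of sufficiently large tree-width.*

b) *If $w\ne1$, then $\hom(F,G_0)=\hom(F,G_1)$ for every $K_t$-minor-free graph $F$.*

*Consequently, $\mathrm{HomInd}(\mathcal F)$ is $\Pi^0_1$-hard for every class $\mathcal F$ of $K_t$-minor-free graphs that has unbounded tree-width.*

*Proof.* Take $n_0\ge20$ from Lemma 3.9, and put $N=n_0+8\alpha$ and $\chi=2^t$. These numbers depend only on $t$ and are built into the algorithm. It outputs the graphs $G_0,G_1$ of Section 3.2. Lemma 3.2 applies to every $K_t$-minor-free graph.

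Let $w=1$. By Lemma 3.3(b), some planar graph has a contradictory labelling. By Theorem 2.2 and Lemma 3.3(a), so does every graph of sufficiently large tree-width. This proves (a).

Let $w\ne1$, and suppose that a $K_t$-minor-free graph distinguishes $G_0$ and $G_1$. By Lemmas 3.2 and 3.5, it carries an odd picture over $K_N$. Lemma 3.7 gives an odd diagram of Euler genus at most $\alpha$ over a complete graph on at least $n_0+4\alpha$ vertices. Lemma 3.8 gives an odd diagram without gadget vertices over a complete graph on at least $n_0$ vertices. This contradicts Lemma 3.9 and proves (b).

For $\mathcal F$ as in the statement, $G_0$ and $G_1$ are therefore indistinguishable over $\mathcal F$ exactly when $w\ne1$. ∎

A class that excludes some minor excludes some $K_t$, so Theorem 1.5 follows.

## 5 Extending the Main Theorem

The negative half of Theorem 4.1 has purely combinatorial consequences.

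**Theorem 5.1.** *For every $t$ there are non-isomorphic graphs that are homomorphism indistinguishable over the $K_t$-minor-free graphs.*

*Proof.* Apply Theorem 4.1 to any $w\ne1$. Labelling each vertex of $K_N$ by its own vertex equation gives a contradictory labelling. By Lemma 3.3(a), the $1$-subdivision of $K_N$ also has one. This graph is bipartite, so it distinguishes $G_0$ and $G_1$ by Lemma 3.2. Hence $G_0\not\cong G_1$. ∎

Following [13], consider a proper colouring $\psi\colon F\to K_N$. A vertex $x$ is *odd* if it has an odd number of neighbours of each colour other than $\psi(x)$. It is *even* if all these numbers are even. The colouring is an *oddomorphism* if every vertex is odd or even, and every colour class contains an odd number of odd vertices.

**Theorem 5.2.** *For every $t$ there is $N$ such that every graph with an oddomorphism to $K_N$ has a $K_t$ minor.*

*Proof.* Take $N$ as in Section 4 and any $w\ne1$. Give each edge $xy$ the value $\psi(x)\psi(y)$. Put $U_x=\{\psi(x)\}$ for odd vertices and $U_x=\emptyset$ for even ones. This is an odd picture over $K_N$. By Lemmas 3.7–3.9, no $K_t$-minor-free graph carries one. ∎

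## 6 Implications for Minor-Closed and Definable Classes

Together with Theorem 1.1, the main theorem classifies all minor-closed classes.

**Corollary 6.1.** *Let $\mathcal F$ be minor-closed. Exactly one of the following holds.*

i) *$\mathcal F$ has bounded tree-width, and $\mathrm{HomInd}(\mathcal F)\in\mathrm{coRP}$.*

ii) *$\mathcal F$ is the class of all graphs, and $\mathrm{HomInd}(\mathcal F)$ is graph isomorphism.*

iii) *$\mathcal F$ is a proper class of unbounded tree-width, and $\mathrm{HomInd}(\mathcal F)$ is $\Pi^0_1$-complete.*

*Proof.* By the graph minor theorem, $\mathcal F$ has finitely many excluded minors. So it is $\mathrm{CMSO}_2$-definable and membership in it is decidable. Case (i) is Theorem 1.1, and case (ii) is Lovász's theorem. In case (iii), hardness is Theorem 4.1. The problem lies in $\Pi^0_1$ because one can search $\mathcal F$ for a distinguishing graph. ∎

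The same two theorems give an exact converse to Theorem 1.1 among classes that exclude a minor.

**Corollary 6.2.** *Let $\mathcal F$ be $\mathrm{CMSO}_2$-definable and exclude some minor. Then $\mathrm{HomInd}(\mathcal F)$ is decidable if and only if $\mathcal F$ has bounded tree-width.*

## 7 Concluding Remarks

Neither hypothesis of Theorem 1.5 can be dropped. The class of forests excludes a minor and gives a decidable relation. The class of all graphs has unbounded tree-width and also gives a decidable relation.

Seppelt's conjecture in [16] has a second part, which asks for a deterministic polynomial-time algorithm in case (i) of Corollary 6.1. We have not addressed that part. Nor do we address Roberson's stronger conjecture [13] that distinct classes closed under minors and disjoint unions always give distinct relations.

Finally, our bound on $N$ in Theorem 5.2 comes from the structure theorem and Ramsey's theorem, and is very large. It would be interesting to know whether $N$ can be taken polynomial in $t$.
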